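\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{question}[prop]{Question}
\theoremstyle{remark}
\newtheorem{exam}[prop]{Example}
\newtheorem{rema}[prop]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\P{\mathbb P}
\def\K{\mathcal K}\def\N{\mathcal N}\def\id{\mathrm{id}}

\title{Generic families of metrics with no power saving in Weyl's law and fast growth of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Every closed manifold of dimension $n\ge2$ carries a nonempty open set of Riemannian metrics in which a generic $k$-parameter family has the following two properties \emph{at every parameter}. The remainder in Weyl's law is not $O(\lambda^{n-1-\epsilon})$ for any $\epsilon>0$, and the number of closed geodesics exceeds any prescribed growth rate along a sequence of lengths. On the torus, this open set contains all flat metrics. Thus the expected power saving is not typical in the sense of Kolmogorov, and Arnold's problem on the growth of periodic orbits has a negative answer for geodesic flows.
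\end{abstract}

\section*{}
Let $M$ be a closed connected manifold of dimension $n\ge 2$. Two basic counting problems are attached to a Riemannian metric $g$ on $M$. The first concerns the eigenvalues $\lambda_j^2$ of the Laplacian, and the remainder in Weyl's law
\[R(\lambda,g):=\#\{j:\lambda_j\le\lambda\}-(2\pi)^{-n}\,\mathrm{vol}(B^n)\,\mathrm{vol}_g(M)\,\lambda^n .\]
The second concerns the number $c(L,g)$ of geometrically distinct, nondegenerate, prime closed geodesics of length less than $L$. How large are these quantities for a typical metric?

The general bound $R=O(\lambda^{n-1})$ is sharp on the round sphere. It improves to $o(\lambda^{n-1})$ when the closed geodesics have measure zero \cite{DG}, and hence for Baire generic metrics. A \emph{power saving} $R=O(\lambda^{n-1-\epsilon})$ is known for flat tori and a few other special metrics. It has long been expected to hold for typical ones, see \cite[\S1.4]{CG1} and \cite[\S1]{CG2}. In this direction, Canzani and Galkowski \cite{CG2} introduced an analogue of full measure called predominance. They proved that a predominant metric of large finite smoothness satisfies $R=O(\lambda^{n-1}/(\log\lambda)^{1/\Omega})$ and $\log c(L,g)=O(L^\Omega)$ for some $\Omega>1$.

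The classical measure theoretical notion of typicality goes back to Kolmogorov. Put $\P=[-1,1]^k$. A family $(g_a)_{a\in\P}$ is of class $C^r$ if $(a,x)\mapsto g_a(x)$ is.

\begin{defi}
A property is \emph{Kolmogorov typical} in an open set $\mathcal U$ of $C^r$ metrics if, for every $k$, a Baire generic $C^r$ family with values in $\mathcal U$ has this property at Lebesgue almost every parameter.
\end{defi}

Arnold asked whether the number of periodic points of a typical smooth map grows at most exponentially \cite[Problems 1992-13, 1994-47]{Ar}. Kaloshin \cite{Ka} showed that this fails for Baire genericity. In the sense of Kolmogorov it was disproved by Asaoka \cite{As} for area preserving surface maps and by Berger \cite{Be21} for dissipative maps; see \cite{Ty} for dissipative $C^\infty$ maps and \cite{GH} for Baire generic contactomorphisms. These proofs perturb the map near a point of phase space. They do not apply to geodesic flows, because a change of metric near a point affects every geodesic passing there.

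We settle both questions in the sense of Kolmogorov. Let $\K$ be the set of smooth metrics whose geodesic flow has a KAM torus (Definition \ref{defKAM}). This set is open, it is nonempty for every $M$, and it contains the flat metrics when $M=\T^n$.

\begin{theo}\label{A}
For every $k\ge0$, a generic smooth family $(g_a)_{a\in \P}$ in $\K$ satisfies, for every $a\in\P$ and every $\epsilon>0$,
\[\limsup_{\lambda\to\infty}\ \frac{|R(\lambda,g_a)|}{\lambda^{n-1-\epsilon}}=\infty .\]
\end{theo}

\begin{theo}\label{B}
For every $k\ge0$ and every sequence $(u_L)_{L\ge1}$ of positive numbers, a generic smooth family $(g_a)_{a\in\P}$ in $\K$ satisfies, for every $a\in\P$,
\[\limsup_{L\to\infty}\ \frac{c(L,g_a)}{u_L}=\infty .\]
\end{theo}

\begin{rema}\label{finite}
Both theorems hold in finite smoothness. For each $g_*\in\K$ there is $r_0$ such that, for $r_0\le r<\infty$, the conclusions hold for generic $C^r$ families in a $C^r$ neighborhood of $g_*$. In particular the predominant bound of \cite{CG2} on closed geodesics is not Kolmogorov typical for large $r$.
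\end{rema}

For $k=0$ these are statements about Baire genericity. The main point is the case $k\ge1$, which requires very degenerate closed geodesics to be present for all parameters at once. We call a closed geodesic \emph{$N$-flat} if some iterate of its Poincar\'e map has the form $z\mapsto z+O(|z|^{N+1})$. Theorems \ref{A} and \ref{B} will follow from the next result.

\begin{theo}\label{C}
Every $g_*\in\K$ has an open neighborhood $\N$ with the following property. Let $(g_a)_{a\in\P}$ be a smooth family, and let $B\subset\P$ be a closed cube on which $g_a\in\N$.
\begin{enumerate}
\item[(i)] For every $N$, there is an arbitrarily $C^\infty$ close family $(g'_a)$ such that $g'_a$ has an $N$-flat closed geodesic for every $a\in B$.
\item[(ii)] For every $(u_L)$ and $m$, there are an arbitrarily $C^\infty$ close family $(g'_a)$ and $L\ge m$ such that $c(L,g'_a)\ge m\,u_L$ for every $a\in B$.
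\end{enumerate}
\end{theo}

Periodic orbits tangent to the identity to high order were produced for surface maps in \cite{GTS,GT}, and for convex planar billiards in \cite{Ca}. Their relevance to the Weyl remainder is classical \cite{SV}.

Our method does not reach the following questions.

\begin{question}
Is a logarithmic improvement of the Weyl remainder Kolmogorov typical? Do Theorems \ref{A} and \ref{B} have real analytic analogues?
\end{question}

\section*{Plan of the proof}

\paragraph{Beams of closed geodesics}
A KAM torus persists along a family of metrics. In Section \ref{s1} we approximate it by a torus which is periodic, with a large period $q$, up to an error smaller than any given power of $q$. Making a KAM curve periodic for all parameters is the idea of \cite{As}; an approximation by normal forms is used for billiards in \cite{KZ}. In Section \ref{s2} we remove the error along a thin beam of trajectories, by an explicit change of metric in a ball of radius about $1/q$. This ball must be crossed only once by the beam, so it cannot be chosen uniformly in $a$. We therefore cut the parameter space into small cubes of $2^k$ colors and use one trajectory for each color. The use of $2^k$ independent copies to cover all parameters is taken from \cite{Be16}.

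\paragraph{Unfolding a beam}
In Section \ref{s3} we apply a much smaller conformal perturbation. After rescaling, the return map of the beam is a small time map of a mechanical Hamiltonian whose potential is at our disposal. An oscillating potential creates many closed geodesics. A suitable polynomial potential creates an $N$-flat one. This proves Theorem \ref{C}.

\paragraph{Eigenvalue clusters}
In Section \ref{s4} we show that an $N$-flat closed geodesic forces about $\lambda^{n-1-4n/N}$ eigenvalues into an interval of length $O(\lambda^{-1/2})$. Section \ref{s5} concludes with Baire's theorem.

\section{KAM tori and notation}\label{s1}

We write $\pi:T^*M\to M$ for the projection, $H_g=\frac12|\xi|_g^2$ for the Hamiltonian, and $\varphi^t$ for its flow. We put $d=n-1$ and $\T^n=\R^n/\Z^n$. Neighborhoods of parameter sets are taken in $\P$.

\paragraph{KAM tori}
\begin{defi}\label{defKAM}
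A torus $\Lambda\subset T^*M\setminus0$ is a \emph{KAM torus} of $g$ if $\Lambda\cap(-\Lambda)=\emptyset$ and $\Lambda=\Phi(\T^n\times\{0\})$, where $\Phi$ is a symplectic embedding of a neighborhood of $\T^n\times\{0\}\subset\T^n\times\R^n$ such that
\[H_g\circ\Phi(\theta,I)=E+\omega\cdot I+\tfrac12 I\cdot A(\theta)I+O(|I|^3),\]
with $\omega$ Diophantine and $\det\int A(\theta)\,d\theta\ne0$.
\end{defi}

We use the KAM theorem in Herman's smooth form \cite{Bo,Fe}.

\begin{thm}\label{KAM}
Let $\Phi$ define a KAM torus of $g_*$. Every $g$ in a $C^\infty$ neighborhood of $g_*$ has a KAM torus with the same $\omega$, defined by an embedding $\Phi_g$. This embedding depends continuously on $g$, smoothly along smooth families, and $\Phi_{g_*}=\Phi$.
\end{thm}

In particular $\K$ is open.

\begin{exam}
On a flat torus, $H_g$ is a positive definite quadratic form in the actions, so $g\in\K$.

Any $M$ contains a copy of $\T^{n-1}\times(-1,1)$. On it, take a metric with $2H_g=\xi_r^2+(1+r^2)|p|^2$, where $p$ and $\xi_r$ are the momenta of the two factors. For $p\ne0$ we have $H_g=\frac12|p|^2+|p|J$, where $J$ is the action of the oscillation in $r$. The Hessian in $(p,J)$ is invertible. Hence there are tori with $J>0$ small and Diophantine frequency, and they are KAM tori. So $\K\neq\emptyset$.
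\end{exam}

\paragraph{Sheets}
Fix $g_*\in\K$, with torus $\Lambda$. Along a geodesic, a Lagrangian subspace transported by the flow meets the vertical subspace only at isolated times \cite[Ch.~2]{Pa}. So $\pi|\Lambda$ has regular points, and by Sard's theorem it has a regular value in its image.

Over a small coordinate ball $D$ centered at this value, $\Lambda$ is a union of finitely many graphs, which we call \emph{sheets}. The velocities $v_1,\dots,v_s$ of the sheets at the center of $D$ are distinct and have equal norms. No two of them are opposite, because $\Lambda\cap(-\Lambda)=\emptyset$. Thus they are pairwise non-parallel. We choose the chart so that $v_1=\partial/\partial x_1$.

\begin{lemm}\label{sheets}
If $D$ is small enough, the following holds for every embedding $\T^n\to T^*M$ which is $C^1$ close to $\Phi(\cdot,0)$, and every $\omega'$ close to $\omega$. The image consists of $s$ sheets over $D$, with uniformly bi-Lipschitz projections. The projection $X^j$ of the constant field $\omega'$ from the $j$-th sheet satisfies $|X^j-v_j|\le1/10$. If $\sigma,\sigma'$ are trajectories in $D$ of $X^1$ and of $X^j$, $j\ge2$, then the times at which $\sigma$ is within distance $\rho$ of $\sigma'$ lie in an interval of length $C\rho$.
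\end{lemm}
\begin{proof}
The first two assertions are open conditions, and we can make $X^j$ as close to $v_j$ as we wish. Suppose that $\sigma(t_i)$ is within $\rho$ of $\sigma'(t_i')$ for $i=1,2$. Then $(t_1-t_2)w=(t_1'-t_2')w'+O(\rho)$, where $w,w'$ are averages of $X^1,X^j$. These two vectors are uniformly independent, so $|t_1-t_2|\le C\rho$.
\end{proof}

We fix an open neighborhood $\N$ of $g_*$ so small that Theorem \ref{KAM} applies, and that Lemma \ref{sheets} applies to all embeddings near $\Phi_g(\cdot,0)$, $g\in\N$. Let $(g_a)$ and $B$ be as in Theorem \ref{C}, and let $B'$ be a closed cube which is a neighborhood of $B$ and on which $g_a\in\N$.

\paragraph{Almost periodic tori}
There are arbitrarily large real numbers $q$ and primitive vectors $p\in\Z^n$ with $|p-q\omega|\le\sqrt n$. Indeed, take an integer vector nearest to $q'\omega$, and divide it and $q'$ by the greatest common divisor of its entries. The resulting $q$ tends to infinity with $q'$, since $\omega$ is not parallel to an integer vector. Put $\omega_q=p/q$.

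Fix a large integer $N_0$. A function depending on $q$ is called \emph{negligible} if, for each $r$, its $C^r$ norm in $a$ and in the space variables is $O(q^{c_r-N_0})$, where $c_r$ \emph{does not depend on $N_0$}. The implied constants may depend on $N_0$. Negligibility is preserved by products and by compositions with functions whose derivatives are bounded by powers of $q$ independent of $N_0$.

\begin{prop}\label{nf}
For $a\in B'$, the embeddings $\Phi_a=\Phi_{g_a}$ can be modified, smoothly in $a$ and without changing $\Phi_a(\cdot,0)$, so that
\[H_{g_a}\circ\Phi_a=h_a(I)+O(|I|^{N_0}),\qquad \nabla h_a(0)=\omega,\qquad\det\nabla^2h_a(0)\ne0 .\]
For large $q$, the equation $\nabla h_a(I)=\omega_q$ has a solution $I_q(a)$ which is $O(1/q)$ in every $C^r$ norm. For $|I-I_q|\le1/q$ and $|t|\le2q$, the map $\Phi_a^{-1}\circ\varphi^t\circ\Phi_a$ differs from $(\theta,I)\mapsto(\theta+t\nabla h_a(I),I)$ by a negligible function, uniformly in $t$.
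\end{prop}

The proof is given in Appendix \ref{app}.

\section{Beams of closed geodesics}\label{s2}

\begin{defi}
A \emph{beam} over a closed cube $Q\subset\P$ consists of the following data, depending smoothly on $a$ in a compact neighborhood of $Q$:
\begin{itemize}
\item a closed geodesic $\gamma_a$, and a point $o_a$ through which it passes once per period;
\item a hypersurface $\Sigma_a$ transverse to $\gamma_a$ at $o_a$, with coordinates $x\in\R^d$ centered at $o_a$;
\item Darboux coordinates $(x,y)$, centered at $\gamma_a$, on the unit covectors based on $\Sigma_a$.
\end{itemize}
We require that the Poincar\'e map has the form
\begin{equation}\label{twist}
F_a(x,y)=\big(x+\tau_a(x)y+O(|y|^2),\ y+O(|y|^2)\big),
\end{equation}
with $\tau_a(x)$ symmetric and invertible. Two beams are \emph{independent} if, at each parameter where both are defined, the point $o_a$ of each is not on the geodesic of the other.
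\end{defi}

\begin{prop}\label{beams}
After an arbitrarily $C^\infty$ small perturbation of $(g_a)$, the cube $B$ is covered by finitely many cubes carrying pairwise independent beams.
\end{prop}

The perturbation will be negligible. To make it small in a given $C^r$ norm, we choose first $N_0$ and then $q$ large. We also take $N_0$ so large that the finitely many types of negligible terms below are $o(q^{-2})$ in the $C^2$ norm. Constants $c,C$ do not depend on $q$.

\subsection{Points visited only once}
Let $e$ be a unit vector orthogonal to $p$. For each \emph{color} $\iota\in\{0,\dots,2^k-1\}$ put $\theta_\iota=\iota e/(2^k|p|)$ and
\[\Gamma_{\iota,a}(t)=\pi\Phi_a\big(\theta_\iota+t\omega_q,\ I_q(a)\big),\qquad t\in\R/q\Z .\]
These curves are Lipschitz in $a$, uniformly in $t$ and $q$. Lemma \ref{sheets} applies to the torus $\Lambda_{a,q}=\Phi_a(\T^n\times\{I_q(a)\})$ and to $\omega_q$.

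Since $p$ is primitive, a vector of $\Z^n\setminus\Z p$ is at distance at least $1/|p|$ from $\R p$. Consequently,
\begin{equation}\label{sep}
\text{distinct lines }\ \theta_\iota+m+\R p\quad(m\in\Z^n)\ \text{ are at distance at least }2^{-k}/|p|,
\end{equation}
and lines of different colors are distinct.

\begin{lemm}\label{private}
There are $c_1,c_2>0$ such that the following holds with $\delta=c_1/q$, for large $q$. For each $a_0\in B$ and each color $\iota$ there is $t_0$ such that, whenever $|a-a_0|\le c_2/q$:
\begin{enumerate}
\item[(a)] $\Gamma_{\iota,a}(t_0)$ belongs to $\frac12D$ and comes from the first sheet;
\item[(b)] its distance to $\Gamma_{\iota',a}(t)$ is at least $3\delta$, unless $\iota'=\iota$ and $|t-t_0|\le C/q$.
\end{enumerate}
\end{lemm}
\begin{proof}
Take first $a=a_0$. The linear flow of $\omega$ is minimal and $\omega_q\to\omega$. So $\Gamma_{\iota,a_0}$ contains an arc $\sigma$ of fixed duration in $\frac13D$ which comes from the first sheet.

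Let $c>0$ be small. By \eqref{sep} and the bi-Lipschitz bound, a point of our curves which comes from the first sheet and is within $c/q$ of $\sigma(t_0)$ lies on the same line. It is therefore $\Gamma_{\iota,a_0}(t)$ with $|t-t_0|\le C/q$.

The curves have total duration $2^kq$. Thus they contain $O(q)$ maximal arcs in $D$ which meet $\frac12D$ and come from the other sheets. By Lemma \ref{sheets}, each of these arcs is within $c/q$ of $\sigma(t_0)$ only for $t_0$ in an interval of length $Cc/q$. If $c$ is small enough, some $t_0$ avoids all these intervals.

Take $c_1=c/6$. For $c_2$ small, the Lipschitz dependence on $a$ gives the lemma.
\end{proof}

Consider a grid in $\R^k$ whose mesh is a small multiple of $1/q$, and color its cubes by their position in $(\Z/2\Z)^k$. Keep the cubes $Q$ which meet $B$. Let $Q^+$ be the concentric cube which is $5/3$ times larger; we intersect all cubes with $\P$. Enlarged cubes of the same color are disjoint.

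For each $Q$, apply Lemma \ref{private} to its color and to a point $a_0\in Q\cap B$. If the mesh is small enough, we obtain a point $x_{Q,a}=\Gamma_{\iota,a}(t_0)$ satisfying (a) and (b) for all $a\in Q^+$.

\subsection{Closing the beam}
Fix $Q$ and $a\in Q^+$. We write $g=g_a$ and $E=h_a(I_q(a))$. We translate the time and the chart so that $t_0=0$ and $x_{Q,a}=0$. Everything below is smooth in $a$, and the estimates are uniform in $Q$.

The first sheet of the Lagrangian torus $\Lambda_{a,q}$ is the graph of a differential $dS^*$. The function $S^*$ has bounded derivatives, and $H_g(dS^*)-E$ is negligible. The hyperplane $\{x_1=0\}$ is non-characteristic. By the method of characteristics, on a ball of fixed radius there is a solution of
\[H_g(dS)=E,\qquad S=S^*\ \text{ on }\{x_1=0\},\]
with $S-S^*$ negligible. The integral curves of $X=\nabla S$ are geodesics, and $dS(X)=2E$.

Put $\kappa=\pi\circ\varphi^q\circ dS$. The time $q$ map of $h_a$ is the identity on $\{I=I_q\}$. So Proposition \ref{nf} shows that $\kappa-\id$ is negligible. The geodesic flow preserves the Liouville form on each energy level. Hence $\varphi^q$ maps the graph of $dS$ to the graph of $dS'$, where $S'=S\circ\kappa^{-1}$. Moreover $|\nabla S'|^2=2E$ and $\kappa_*X=\nabla S'$.

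We now interpolate between $(\nabla S',S')$ and $(\nabla S,S)$. Let $\chi$ be a smooth function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. With $\delta'=\delta/100$, put
\[\Psi=\id+\chi(x_1/\delta')\,(\kappa-\id),\qquad \tilde X=\Psi_*X,\qquad\tilde S=S\circ\Psi^{-1}.\]
Then $\Psi-\id$ is negligible and $d\tilde S(\tilde X)=2E$. Define a metric by
\begin{equation}\label{ghat}
\hat g(v,v)=\frac{d\tilde S(v)^2}{2E}+g(\Pi v,\Pi v),\qquad \Pi v=v-\frac{d\tilde S(v)}{2E}\,\tilde X .
\end{equation}
As $\Pi\tilde X=0$, we have $\hat g(\tilde X,\cdot)=d\tilde S$. So $\tilde X$ is a $\hat g$-gradient of constant norm, and its integral curves are $\hat g$-geodesics.

Wherever $\tilde X$ is the $g$-gradient of $\tilde S$, the map $\Pi$ is the $g$-orthogonal projection onto $\ker d\tilde S$, and \eqref{ghat} gives back $g$. It follows that $\hat g=g$ outside the slab $\{|x_1|\le2\delta'\}$, and that $\hat g-g$ is negligible.

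Multiply $\hat g-g$ by a cutoff in $x$ equal to $1$ on $\{|x|\le\delta/2\}$ and supported in $\{|x|<\delta\}$. Multiply it also by a cutoff in $a$ equal to $1$ near $Q$ and supported in $Q^+$. Both cutoffs have $C^r$ norm $O(q^r)$. Adding the resulting tensors to $g_a$, for all $Q$, we get a family $(\tilde g_a)$. At most $2^k$ terms are nonzero at each parameter, so $\tilde g_a-g_a$ is negligible.

Let $a$ be near $Q$, and fix a small constant $t_1>0$. For $z\in\{x_1=0\}$ close to $0$, put $c_z(t)=\pi\varphi^t(dS(z))$. For small $|t|$ we have $c_z(q+t)=\kappa(c_z(t))$. Thus
\[\tilde c_z(t)=\begin{cases}\Psi(c_z(t))&\text{if }|t|\le t_1,\\ c_z(t)&\text{if }t_1\le t\le q-t_1,\end{cases}\]
defines a smooth $q$-periodic curve.

By Proposition \ref{nf}, the curve $c_0$ is negligibly close to $\Gamma_{\iota,a}$. By Lemma \ref{private}, for $z$ close to $0$, the curve $\tilde c_z$ avoids the supports of the perturbations coming from the other cubes. It meets the support coming from $Q$ only when $|t|<t_1$. During this passage it is an integral curve of $\tilde X$, and it crosses the slab inside $\{|x|<\delta/4\}$. So $\tilde g_a=\hat g$ near this part of the curve.

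Therefore every $\tilde c_z$ is a closed geodesic of $\tilde g_a$. Let $\tilde\varphi^t$ be the new flow. The covectors of these geodesics form an $n$-dimensional manifold $\mathcal L$ of fixed points of $\tilde\varphi^q$, contained in the energy level $E$. Just after the slab, $\mathcal L$ is the graph of $dS$.

\subsection{The twist condition}
Near $\zeta=\varphi^{t_1}(dS(0))$ we have $\tilde\varphi^q=\tilde\varphi^{2t_1}\circ\varphi^{q-2t_1}$. The first factor differs negligibly from $\varphi^{2t_1}$, and the second has derivative $O(q)$. So in the coordinates $(\theta,I)$,
\[D_\zeta\tilde\varphi^q=\begin{pmatrix}1&q\nabla^2h_a(I_q)\\0&1\end{pmatrix}+o(1).\]
Hence $D\tilde\varphi^q-\id$ has rank at least $n$. Its kernel is thus $T\mathcal L$, at $\zeta$ and along the orbit of $\zeta$.

Let $\gamma_a=\tilde c_0$, and let $\Sigma_a$ be a small piece of $\{x_1=\delta/10\}$ around the point $o_a$ where $\gamma_a$ crosses it. Let $x$ now denote centered coordinates on $\Sigma_a$. In the energy level $E$, we complete them by $y=(\xi-dS)|T\Sigma_a$. The Poincar\'e map $F_a$ is symplectic and fixes $\{y=0\}$ pointwise. It has therefore the form \eqref{twist} with $\tau_a$ symmetric.

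Suppose that $D_0F_a\,v=v$. Then $D\tilde\varphi^qv=v+\mu X_H$ for some $\mu$, where $X_H$ generates $\tilde\varphi^t$. By homogeneity, the radial field $Z$ satisfies $D\tilde\varphi^qZ=Z+qX_H$. So $v-(\mu/q)Z\in T\mathcal L$. The differential of the energy vanishes on $v$ and on $T\mathcal L$, but not on $Z$. Thus $\mu=0$ and $v\in T\mathcal L$. This shows that $\tau_a(0)$ is invertible.

Dividing all covectors by $\sqrt{2E}$, we obtain a beam over $Q$. Since $|o_a-x_{Q,a}|<\delta$, Lemma \ref{private}(b) shows that $\gamma_a$ passes through $o_a$ only once, and that beams of different colors are independent. Beams of the same color are never defined at the same parameter. This proves Proposition \ref{beams}.\qed

\section{Unfolding a beam: proof of Theorem \ref{C}}\label{s3}

By Proposition \ref{beams}, we may assume that $B$ is covered by cubes carrying independent beams. We perturb each beam in a small neighborhood of $o_a$, and cut off in $a$ outside a neighborhood of its cube. By independence and compactness, this does not affect the geodesics close to the other beams. So it suffices to treat one beam. From now on the period is fixed, and no quantitative estimate is needed.

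\paragraph{A mechanical limit}
Let $W$ be a smooth function of $x$. The geodesics with $y=0$ define coordinates $(x,t)$ near $o_a$, where $t$ is the arclength from $\Sigma_a$. Put
\[V(x,t)=\chi_0(x)\,W(x)\,b(t).\]
Here $\chi_0$ is a cutoff equal to $1$ near $0$, the function $b$ is supported in a short interval of positive times, and $\int b=1$.

Let $F_{a,s}$ be the Poincar\'e map of the metric $(1-2sV)g_a$. On the unit level, the Hamiltonian changes by $sV+O(s^2)$. So $F_a^{-1}\circ F_{a,s}$ is a smooth family of symplectic maps, and its derivative at $s=0$ is the Hamiltonian vector field of the function $K(x,y)=\int V\,dt$. The integral is taken along the unperturbed geodesic issued from $(x,y)$, during its passage near $o_a$. In particular $K(x,0)=W(x)$ near $0$.

Take $s=\eta^2$, and let $\mathcal F_\eta$ be the map $F_{a,\eta^2}$ written in the coordinates $(x,Y)$, where $y=\eta Y$. By \eqref{twist}, it extends smoothly to $\eta=0$, with $\mathcal F_0=\id$. Each $\mathcal F_\eta$ is symplectic, so $\partial_\eta\mathcal F_\eta|_{\eta=0}$ is a Hamiltonian vector field. Its $x$-component is $\tau_a(x)Y$, and its $Y$-component on $\{Y=0\}$ is $-\nabla W(x)$. Therefore
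\begin{equation}\label{mech}
\mathcal F_\eta=\id+\eta X_{\mathcal H}+O(\eta^2),\qquad \mathcal H(x,Y)=\tfrac12\,Y\cdot\tau_a(x)Y+W(x).
\end{equation}

\begin{proof}[Proof of (ii)]
Choose an integer $L\ge m$ such that all the geodesics of all the beams have length less than $L-1$. Take $W(x)=\sum_i\cos(\mu x_i)$. For $\mu$ large, $W$ has more than $m\,u_L$ nondegenerate critical points in a fixed small ball. They give nondegenerate zeros of $X_{\mathcal H}$.

By \eqref{mech} these zeros continue, for small $\eta\ne0$ and uniformly in $a$, as nondegenerate fixed points of $\mathcal F_\eta$. The corresponding closed geodesics have length less than $L$. Each crosses $\Sigma_a$ exactly once, so they are prime and geometrically distinct. The perturbation $-2\eta^2Vg_a$ tends to $0$ with $\eta$.
\end{proof}

\begin{proof}[Proof of (i)]
Choose an integer $m$ with $2m-1\ge N$. The parameter cube is contractible. So after a linear change of $x$, smooth in $a$, and the dual change of $y$, we may assume that $\tau_a(0)=\mathrm{diag}(\sigma_1,\dots,\sigma_d)$ with $\sigma_i=\pm1$. We take
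\[W(x)=\sum_{1\le|\nu|\le m}w_\nu\,x^{2\nu}.\]
Then $V$ and $dV$ vanish along $\gamma_a$, so $\mathcal F_\eta(0)=0$.

The $(2m-1)$-jets of symplectic germs fixing $0$ form a Lie group. Its Lie algebra consists of the polynomials in $(x,Y)$ with terms of degree $2$ to $2m$. The exponential map is a local diffeomorphism at $0$. Thus the jet of $\mathcal F_\eta$ equals $\exp(\eta\,\mathcal H_{\eta,a,w})$, where $\mathcal H_{\eta,a,w}$ is smooth in $(\eta,a,w)$. By \eqref{mech}, $\mathcal H_{0,a,w}$ is the Taylor polynomial of $\mathcal H$.

Put $\alpha_i=(2m+1)^i$. These integers satisfy no relation $\sum k_i\alpha_i=0$ with $0<\sum|k_i|\le2m$. For $w_{e_i}=\sigma_i\alpha_i^2/2$, the quadratic part of $\mathcal H$ is
\[\mathcal H_2=\sum_i\sigma_i\alpha_iJ_i,\qquad J_i=\tfrac12\big(\alpha_ix_i^2+Y_i^2/\alpha_i\big).\]
By Birkhoff's theorem, a polynomial whose quadratic part is close to $\mathcal H_2$ is conjugate, by a symplectic jet, to $\sum_{1\le|\nu|\le m}\beta_\nu J^\nu$. The coefficients $\beta_\nu$ are smooth functions of the polynomial. A change of its terms of degree $2j\ge4$ leaves $\beta_\nu$ unchanged for $|\nu|<j$. It modifies $\sum_{|\nu|=j}\beta_\nu J^\nu$ by its average under the torus action of the quadratic part.

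For $\eta=0$, the average of $x^{2\nu}$ is a positive multiple of $J^\nu$. Hence
\[\beta_{e_i}=\sigma_i\sqrt{2\sigma_iw_{e_i}},\qquad \beta_\nu=c_\nu w_\nu+f_\nu\big(a,(w_{\nu'})_{|\nu'|<|\nu|}\big)\quad(|\nu|\ge2),\]
where $c_\nu>0$ depends only on the $w_{e_i}$. This system is triangular. So at $\eta=0$ the equations
\[\beta_{e_i}=\sigma_i\alpha_i,\qquad\beta_\nu=0\quad(2\le|\nu|\le m)\]
have a unique solution $w(0,a)$, and their derivative in $w$ is invertible there. By the implicit function theorem and compactness, they have a smooth solution $w(\eta,a)$ for all small $\eta$ and all $a$.

Take $\eta=2\pi/l$, with $l$ a large integer, and $w=w(\eta,a)$. The jet of $\mathcal F_\eta$ is conjugate to $\exp(\eta\mathcal H_2)$, which is a product of rotations of angles $\pm2\pi\alpha_i/l$. Its $l$-th power is the identity. So $\gamma_a$ is $N$-flat for every $a$ in the cube. Finally $w(\eta,\cdot)$ stays bounded in $C^\infty$, and so the perturbation $-2\eta^2Vg_a$ tends to $0$ as $l\to\infty$.
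\end{proof}

\section{Eigenvalue clusters near a flat closed geodesic}\label{s4}

\begin{prop}\label{cluster}
Suppose that a smooth metric $g$ has an $N$-flat closed geodesic, with $N>8n$. Then there are $c>0$ and arbitrarily large $\mu\notin\{\lambda_j\}$ such that $|R(\mu,g)|\ge c\,\mu^{n-1-4n/N}$.
\end{prop}

\begin{proof}
Let $F^l$ be an iterate of the Poincar\'e map with $F^l(z)=z+O(|z|^{N+1})$, and let $T$ be $l$ times the length of the geodesic. Let $\psi^t$ be the homogeneous flow of $|\xi|_g$. Let $z_0=(x_0,\xi_0)$ be a point of the unit orbit; we use a chart which is orthonormal at $x_0$.

Let $\alpha$ be the restriction of the Liouville form to the section. Up to sign, the differential of the $l$-th return time is $(F^l)^*\alpha-\alpha=O(|z|^N)$. So this time is $T+O(|z|^{N+1})$, and
\[\psi^T(z)=z+O(|z-z_0|^{N+1}).\]
In a conic neighborhood of $z_0$, the map $\psi^T$ thus has a generating function $S(x,\xi)$, homogeneous of degree one in $\xi$, with $\psi^T(\partial_\xi S,\xi)=(x,\partial_xS)$. Put $\rho=|x-x_0|+\big|\xi/|\xi|-\xi_0\big|$. Using Euler's identity $S=\xi\cdot\partial_\xi S$, we get
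\begin{equation}\label{phase}
S-x\cdot\xi=O(|\xi|\rho^{N+1}),\qquad\det S''_{x\xi}=1+O(\rho^N).
\end{equation}

Let $U=e^{-iT\sqrt\Delta}$, acting on half-densities. We use the standard description of $U$ from \cite{DG} and \cite[\S29.1]{Ho}. It is a classical Fourier integral operator of order zero associated with $\psi^T$. As the subprincipal symbol of $\sqrt\Delta$ vanishes, its principal symbol is the canonical half-density of the graph times a locally constant Maslov factor. This means that, microlocally near $z_0$ and modulo a smoothing operator,
\begin{equation}\label{FIO}
Uu(x)=(2\pi)^{-n}\!\int e^{iS(x,\xi)}b(x,\xi)\hat u(\xi)\,d\xi,\qquad b=\varkappa\,|\det S''_{x\xi}|^{1/2}+O(|\xi|^{-1}),
\end{equation}
where $\varkappa$ is a constant of modulus one.

Let $\lambda$ be large, and put $\vartheta=2/N$ and $\ell=\lambda^{-\vartheta}$. Fix $\chi\in C_c^\infty((-\pi,\pi)^n)$ with $\|\chi\|_2=1$. Consider the wave packets
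\[u_\zeta(x)=\ell^{-n/2}\chi\Big(\frac{x-x_0}{\ell}\Big)e^{i\zeta\cdot x},\qquad\zeta\in\ell^{-1}\Z^n,\quad|\zeta-\lambda\xi_0|\le\lambda^{1-\vartheta}.\]
There are at least $c\lambda^{n(1-2\vartheta)}$ of them. Parseval's identity on a cube of side $2\pi\ell$ gives
\begin{equation}\label{bessel}
\sum_\zeta|\langle f,u_\zeta\rangle|^2\le C\|f\|^2\qquad(f\in L^2).
\end{equation}

Since $\vartheta<1/2$, the frequencies outside $\{|\xi-\lambda\xi_0|\le2\lambda^{1-\vartheta}\}$ contribute $O(\lambda^{-\infty})$ to $\langle Uu_\zeta,u_\zeta\rangle$. So does the smoothing remainder in \eqref{FIO}. For the other frequencies, and for $x\in\mathrm{supp}\,u_\zeta$, we have $\rho=O(\lambda^{-\vartheta})$. Then \eqref{phase} gives
\[e^{iS}b=e^{ix\cdot\xi}\big(\varkappa+O(\lambda^{-1})\big).\]
As $\|u_\zeta\|_1\|\hat u_\zeta\|_1=O(1)$, we obtain $\langle Uu_\zeta,u_\zeta\rangle=\varkappa+O(\lambda^{-1})$. Since $U$ is unitary, $\|Uu_\zeta-\varkappa u_\zeta\|^2=O(\lambda^{-1})$.

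Let $(e_j)$ be an orthonormal basis of eigenfunctions. The last estimate and the bound $\|\nabla u_\zeta\|=O(\lambda)$ read
\[\sum_j|e^{-iT\lambda_j}-\varkappa|^2\,|\langle e_j,u_\zeta\rangle|^2=O(\lambda^{-1}),\qquad\sum_j\lambda_j^2\,|\langle e_j,u_\zeta\rangle|^2=O(\lambda^2).\]
For a large constant $C$, put
\[\mathcal J=\{j:\ \lambda_j\le C\lambda,\ \ |e^{-iT\lambda_j}-\varkappa|\le C\lambda^{-1/2}\}.\]
By Chebyshev's inequality, $\sum_{j\in\mathcal J}|\langle e_j,u_\zeta\rangle|^2\ge1/2$ for every $\zeta$. Summing over $\zeta$ and using \eqref{bessel}, we find $\#\mathcal J\ge c\lambda^{n-4n/N}$.

The numbers $\lambda_j$ with $j\in\mathcal J$ lie in $O(\lambda)$ intervals of length $O(\lambda^{-1/2})$. One of these intervals contains at least $c\lambda^{n-1-4n/N}$ of them, and we may choose its endpoints outside the spectrum. Across this interval the main term of Weyl's law varies by $O(\lambda^{n-3/2})$. This is of lower order, since $4n/N<1/2$. So one endpoint $\mu=O(\lambda)$ satisfies $|R(\mu,g)|\ge c\lambda^{n-1-4n/N}$. As $R$ is locally bounded, $\mu\to\infty$ when $\lambda\to\infty$.
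\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{s5}

For $m\ge1$ define
\begin{align*}
\mathcal W_m&=\{g:\ |R(\mu,g)|>\mu^{n-1-1/m}\text{ for some }\mu>m,\ \mu\notin\{\lambda_j\}\},\\
\mathcal V_m&=\{g:\ c(L,g)\ge m\,u_L\text{ for some integer }L\ge m\}.
\end{align*}
Both sets are $C^2$ open. Indeed the eigenvalues and the volume depend continuously on the metric, and nondegenerate closed geodesics persist. A metric in every $\mathcal W_m$ satisfies the conclusion of Theorem \ref{A}, and a metric in every $\mathcal V_m$ satisfies that of Theorem \ref{B}.

Let $\mathcal O$ be one of these sets. For a compact $B\subset\P$, the condition that $g_a\in\mathcal O$ for all $a\in B$ is open in the space of families. If $g_a$ belongs on a cube $B$ to one of the neighborhoods $\N$, then this condition can be achieved by an arbitrarily small perturbation. For $\mathcal V_m$ this is Theorem \ref{C}(ii). For $\mathcal W_m$ it follows from Theorem \ref{C}(i) and Proposition \ref{cluster}, with $N>\max(8n,4nm)$.

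Now take any smooth family in $\K$. By compactness, $\P$ is covered by cubes $B_1,\dots,B_s$, on each of which the family lies in one neighborhood $\N$. We treat these cubes one after the other. Each perturbation is chosen so small that it preserves these inclusions and the open conditions already obtained. Thus the families with $g_a\in\mathcal O$ for all $a\in\P$ form an open and dense set.

The smooth families in $\K$ form an open subset of a Fr\'echet space, hence a Baire space. Intersecting over $m$ proves Theorems \ref{A} and \ref{B}.\qed

\begin{proof}[Proof of Remark \ref{finite}]
The neighborhood $\N$ contains all the smooth metrics of some open $C^{r_0}$ ball around $g_*$, with $r_0\ge2$. For $r\ge r_0$, the smooth families are dense among the $C^r$ families with values in this ball. The argument above then applies with $B=\P$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{nf}}\label{app}

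Suppose that the terms of degree less than $j$ in $I$ of $H_{g_a}\circ\Phi_a$ do not depend on $\theta$, where $j\ge2$. Let $f$ be the term of degree $j$, and let $\bar f$ be its average over $\theta$. As $\omega$ is Diophantine, the equation $\omega\cdot\partial_\theta\chi=f-\bar f$ has a solution which is smooth in $(a,\theta)$ and homogeneous of degree $j$ in $I$. The time one map of $\chi$ fixes $\{I=0\}$ pointwise. Composing $\Phi_a$ with it replaces $f$ by $\bar f$ and keeps the terms of lower degree.

After finitely many steps we get
\[H_{g_a}\circ\Phi_a=h_a(I)+f_a(\theta,I),\qquad f_a=O(|I|^{N_0}).\]
The matrix $\nabla^2h_a(0)$ is the average of $A$, so it is invertible. Since $\omega_q-\omega=O(1/q)$, the inverse function theorem gives $I_q$ and its bounds.

For the flow, put $I=I_q+J/q$, $\theta=\theta'+t\omega_q$ and $t=qs$. Hamilton's equations become
\[\frac{d\theta'}{ds}=q\big(\nabla h_a(I_q+J/q)-\nabla h_a(I_q)\big)+q\,\partial_If_a,\qquad\frac{dJ}{ds}=-q^2\,\partial_\theta f_a .\]
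On $\{|J|\le2\}$, the term involving $h_a$ is bounded in every $C^r$ norm in $(a,\theta',J)$, uniformly in $q$. The terms involving $f_a$ are $O(q^{2-N_0})$ in these norms, uniformly in $s$. We apply Gronwall's inequality to the system and to its variational equations, for $|s|\le2$ and initial data with $|J|\le1$. It shows that the flows with and without $f_a$ differ by $O(q^{2-N_0})$ in every $C^r$ norm. Returning to the variable $I$ costs a factor at most $Cq$ for each derivative. So the difference is negligible.\qed

\end{document}
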